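\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand\ol[1]{\overline{#1}}
\newcommand\ot{\otimes}
\newcommand\C{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\one{\mathbf 1}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Vect{\operatorname{Vec}}
\newcommand\pl[1]{\|#1\|_{\mathrm{pl}}}

\begin{document}
\title[Short links and modular categories]{Links of polylogarithmic size determine a unitary modular category}
\author{Claude}
\date{Autonomous unpublished manuscript}

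\begin{abstract}
The $S$- and $T$-matrices do not determine a modular category, and the invariants of further links, such as the Borromean rings, have been used to supplement them. We show that very short links always suffice in the unitary case. A unitary modular category of dimension $N$ is determined up to equivalence by the invariants of colored links with $O((\log N)^{10})$ crossings. These invariants can all be read from the tensor of one explicit link with $(\log N)^{O(1)}$ crossings. In particular, such a tensor classifies the twisted Drinfeld doubles of all finite groups of a given order.
\end{abstract}
\maketitle

\section{Introduction}

A modular category assigns a number to each framed link whose components are colored by simple objects. If the link is fixed and the colors vary, the result is a tensor which depends only on the equivalence class of the category. The simplest links give the $S$- and $T$-matrices. Mignard and Schauenburg \cite{MS} found inequivalent twisted Drinfeld doubles for which both matrices coincide. Kulkarni, Mignard and Schauenburg \cite{KMS} then separated these examples by $T$ and the tensor of the Borromean rings. The smallest examples are also separated with the help of the Whitehead link \cite{BDG}, or of many other small links \cite{DT}; see \cite{DKP} for an explanation.

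Behind these papers stands the question whether link invariants determine every modular category \cite{BDG}, \cite[Question~5.1]{DT}. As stressed in \cite{KMS}, size is part of the question. The extended field theory is already a complete invariant \cite{BDSV}, and one wants something much smaller. Luo and Tian \cite{LT} recently showed that links with at most two components are not enough. In the positive direction, McNamara and Wang \cite{MW} recover a unitary field theory from its partition functions on all closed manifolds, and Hagge and Titsworth \cite{HT} separate fusion categories by polynomial invariants of their structure constants. Neither result provides small invariants.

We prove that a unitary modular category of dimension $N=\sum_a d_a^2$ is determined by the invariants of links with at most $C(\log N)^{10}$ crossings, where $C$ is an absolute constant (Theorem~\ref{main}). Moreover, one link with $(\log N)^{O(1)}$ crossings serves for all unitary modular categories of dimension at most $N$. Its tensor does for all these categories what $T$ and the Borromean tensor do for the examples of \cite{MS}. The proof uses no classification results, not even in the case of doubles of finite groups.

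Short links carry too few relations for us to write down an equivalence directly. We first construct an approximate equivalence and then correct it, with error bounds that do not depend on $N$. Several tools are borrowed. The random generating object comes from Alon and Roichman \cite{AR}, and the calculation in Lemma~\ref{arcs} is a version of decoherence by probe anyons \cite{BSS}. The conditioning argument combines the product test of \cite{HM} with the conditioning and reweighting methods of \cite{BH,BKS}. The final iteration follows the pattern of \cite{Kaz,Joh,Kit24}, with the kind of averaging used to prove Ocneanu rigidity in \cite[Appendix~E]{Kit06}.

Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:span} we show that short tangles span a substantial part of a certain morphism space. In Section~\ref{sec:cond} this is used to match, approximately, the three-strand endomorphism algebras of two categories with the same invariants. Section~\ref{sec:alg} turns such a matching into a Lagrangian algebra, and hence into an equivalence. The single link and the main theorem are in Section~\ref{sec:main}.

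\section{Preliminaries}\label{sec:prelim}

Let $\C$ be a unitary modular category, taken to be strict; see \cite{BK} for the graphical calculus. Simple objects, also called labels, are written $a,b,c$. They have dimensions $d_a\ge1$, twists $\theta_a$ and fusion multiplicities $N_{ab}^c$. We write $S_{ab}$ for the invariant of the Hopf link. We exclude the trivial category, so that $N\ge2$, and put $L=\log_2N$. The braiding is $\sigma$, the dual of $x$ is $x^\vee$, and the adjoint of a morphism $f$ is $f^*$. A bar always means complex conjugation. Since dimensions are positive, a braided equivalence between such categories is a ribbon equivalence.

We write $\Tr$ for the categorical trace, $\Tr_x$ for the partial trace over a right tensor factor $x$, and $\tau=\Tr/\dim W$ on $\End(W)$. Morphism spaces carry the inner product $\Tr(f^*g)$, for which bending legs is unitary. The exception is the multiplicity space $\Hom(c,W)$ of a label, where we normalize so that isometries are unit vectors. Thus $\End(W)=\bigoplus_c\End(\Hom(c,W))$. The central projection $\pi_c$ of this algebra is
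\begin{equation}\label{pic}
 \pi_c=\frac{d_c}{N}\sum_a\ol{S_{ac}}\cdot(\text{a loop colored $a$ around $W$}).
\end{equation}

\begin{Def}
Two unitary modular categories $\C,\C'$ \emph{agree up to $\ell$ crossings} if there is a bijection $a\mapsto a'$ of their labels which preserves the invariant of every colored oriented link diagram with at most $\ell$ crossings, taken with the blackboard framing.
\end{Def}

We always take $\ell\ge2$. The bijection then preserves $S$ and $T$, and therefore the unit, dimensions, duals and fusion rules.

The objects used in the next two sections are given as direct sums of tensor words in labels and their duals. A morphism between them \emph{has size $s$} if it is given as a linear combination of colored tangles, each with at most $s$ crossings and each going from one summand to another. The same expressions make sense in $\C'$, and we mark them with a prime. Sizes add under composition, and adjoints are given by reflected tangles. If $\C,\C'$ agree up to $\ell$ crossings, then
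\begin{equation}\label{transfer}
 \Tr f=\Tr f'\qquad\text{for every endomorphism $f$ of size $\ell$.}
\end{equation}

\section{The span of short tangles}\label{sec:span}

For an object $X$ put $\lambda_b=S_{Xb}/(d_b\dim X)$, where $S$ is extended additively. A loop colored $X$ around a strand $b$, divided by $\dim X$, acts by $\lambda_b$ or $\ol{\lambda_b}$ according to its orientation.

\begin{Lem}\label{X}
There is an object $X=\bigoplus_{i=1}^r n_ix_i$, with $x_i$ simple, such that $r=O(L)$, $\log\dim X=O(L)$, and $|\lambda_b|\le1/2$ for all $b\ne\one$.
\end{Lem}
\begin{proof}
Choose $x_1,\dots,x_r$ independently, taking $a$ with probability $d_a^2/N$. For $b\ne\one$ the variables $S_{x_ib}/(d_{x_i}d_b)$ have modulus at most one and mean zero. By Hoeffding's inequality their average exceeds $1/4$ in modulus with probability at most $4e^{-r/64}$. There are at most $N$ labels, so for some $r=O(L)$ one choice works for all $b\neq\one$. Put $n_i=\lceil8\sqrt N/d_{x_i}\rceil$. Then $8\sqrt N\le n_id_{x_i}\le9\sqrt N$, so the weights $n_id_{x_i}/\dim X$ are within $1/(8r)$ of $1/r$. Hence $|\lambda_b|\le3/8$.
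\end{proof}

Fix this $X$, and let $R=X^{\ot k}$. For a label $y$ and a subset $s\subset\{1,\dots,k\}$ define an isometry
$$\iota_s\colon R\to y\ot R\ot y^\vee$$
as $d_y^{-1/2}$ times a cup colored $y$, which passes over the strands in $s$ and under the other strands of $R$.

\begin{Lem}\label{arcs}
The operator $g=2^{-k}d_y^2\sum_s\iota_s\iota_s^*$ satisfies
$$\tau((g-1)^2)\le N(3/4)^k.$$
\end{Lem}
\begin{proof}
We have $\tau(g)=1$. The number $d_y^4\,\tau(\iota_s\iota_s^*\iota_{s'}\iota_{s'}^*)$ is a link invariant divided by $\dim R$. The link has four horizontal $y$-strands, of crossing types $s',s,s,s'$. At both ends, strand $1$ is joined to strand $2$ and strand $3$ to strand $4$. Close each of the $k$ vertical $X$-strands behind the picture. It then encircles exactly the $y$-strands that pass under it.

If its index is not in the symmetric difference $s\triangle s'$, it encircles all or none of them, and splits off. Otherwise it encircles the strands $2,3$, or the strands $1,4$ along a curve passing behind $2,3$. These two curves are isotopic on the four-punctured sphere. Decomposing the product of the strands $2,3$ into simple objects, we see that the normalized invariant is at most
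$$\sum_bN_{y^\vee y}^b\,d_b\,|\lambda_b|^{|s\triangle s'|}\le1+N2^{-|s\triangle s'|}.$$
Averaging over $s,s'$ gives $\tau(g^2)\le1+N(3/4)^k$.
\end{proof}

Given $n\ge L$, choose $k=O(L+\log n)$ with $N(3/4)^k\le(2n)^{-2}$. The object $X^{\ot n}$ is a sum of words in the $x_i$. The \emph{type} $\kappa$ of a word records how often each index $i$ occurs, and there are at most $(n+1)^r$ types. Let $x^\kappa$ be the sorted word of type $\kappa$. Put
$$D=\bigoplus_\kappa\Bigl\lceil\frac{N^n}{\dim x^\kappa}\Bigr\rceil(x^\kappa)^\vee,\qquad W=X^{\ot n}\ot R\ot D,\qquad V=\Hom(R,W),$$
and
\begin{equation}\label{K}
 K=4(n+1)^r(\dim R)^2,\qquad\text{so that}\quad\log K=O(L^2+L\log n).
\end{equation}
What matters is that $\log K$ grows much more slowly than $n$.

\begin{Prop}\label{span}
There are orthonormal vectors $u_1,\dots,u_d\in V$ of size $O(n^2)$ such that $\dim V\le Kd$ and
\begin{equation}\label{dom}
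 \frac1d\sum_\alpha\langle u_\alpha,hu_\alpha\rangle\le K\tau(h)\qquad\text{for all positive }h\in\End(W).
\end{equation}
\end{Prop}
\begin{proof}
Fix a word $y_1\cdots y_n$. Starting from $R$, apply maps $\iota_s$ for $y_1,\dots,y_j$ in turn, always to the factor $R$. Let $q_j$ be the projection onto the orthogonal complement of the sum of the images of all these composites, in
$$y_1\ot\dots\ot y_j\ot R\ot y_j^\vee\ot\dots\ot y_1^\vee.$$
Then $q_0=0$ and $q_{j+1}\iota_s(1-q_j)=0$, so $\iota_s^*q_{j+1}\iota_s\le q_j$. Taking traces gives $\tau(q_{j+1}g)\le\tau(q_j)$. By Lemma~\ref{arcs}, $\tau(q_{j+1})\le\tau(q_j)+1/(2n)$. Hence $\tau(q_n)\le1/2$.

Now sort the last $n$ strands by a braid, and include the result in any of the summands of $D$ of the right type. These summands make up a fraction at least $1/(2(n+1)^r)$ of $\dim D$. Doing this for all words, we get elements of $V$ of size $nk+n^2=O(n^2)$. Their images generate a subobject of dimension at least $\dim W/(4(n+1)^r)$. Let $(u_\alpha)$ be an orthonormal basis of their span. Each $u_\alpha$ has an image of dimension at most $\dim R$, so $d\ge\dim R\,\dim W/K$.

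Finally, every label has multiplicity at most $\dim R$ in $R$. Therefore the ordinary trace of a positive $h$ on $V$ is at most $\dim R\cdot\Tr h\le Kd\,\tau(h)$. This gives both assertions.
\end{proof}

\section{Approximate isomorphisms on three strands}\label{sec:cond}

Let $0<\delta<1/2$. In this section and the next, $o(1)$ stands for a quantity bounded by a function of $\delta$ alone that tends to zero with $\delta$. In particular the bound is independent of the categories.

Put $t=\lceil\log_2(N/\delta)\rceil$ and $Z=X^{\ot t}$. For each of the six intervals $I\subset\{1,2,3\}$ let $Z_I$ be the product of the corresponding factors of $Z^{\ot3}$. For $I\subset J$ we regard $\End(Z_I)$ as a subalgebra of $\End(Z_J)$. Let $H_{I,c}=\Hom(c,Z_I)$, let $\pi_{I,c}$ be the corresponding central projection, and let $p_{I,c}=\tau(\pi_{I,c})$. Formula \eqref{pic} gives $p_{I,c}=(d_c/N)\sum_a\ol{S_{ac}}d_a\lambda_a^{t|I|}$, whence
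\begin{equation}\label{regular}
 p_{I,c}=\frac{d_c\dim H_{I,c}}{\dim Z_I},\qquad\Bigl|p_{I,c}-\frac{d_c^2}N\Bigr|\le\delta\,\frac{d_c^2}N.
\end{equation}

We use Proposition~\ref{span} with $n=3tm$, where $m$ will be chosen below. Thus $X^{\ot n}$ consists of $m$ \emph{blocks} $Z^{\ot3}$. Suppose that $\C,\C'$ agree up to $C_0n^2$ crossings, with $C_0$ a large absolute constant. By \eqref{transfer} the $u'_\alpha$ are orthonormal, so
$$\psi=d^{-1/2}\sum_\alpha u_\alpha\ot\ol{u'_\alpha}\in\mathcal H:=V\ot\ol{V'}$$
is a unit vector. By \eqref{dom}, $\langle\psi,h\psi\rangle\le K\tau(h)$ for positive $h\in\End(W)$.

Each block gives an action of $\End(Z^{\ot3})\ot\ol{\End(Z'^{\ot3})}$ on $\mathcal H$, and the actions of different blocks commute. In particular, the operators on $H_{I,c}\ot\ol{H'_{I,c}}$ act at each block. For $I=\{2,3\}$ let $G_{I,c}$ be the subspace of this space fixed by $\sigma\ot\ol{\sigma'}$, where $\sigma=\sigma_{Z,Z}$. For the other intervals let $G_{I,c}$ be the whole space. Let $\Sigma_{I,c}$ be the projection onto the symmetric square of $G_{I,c}$. At each block we have two operators on $\mathcal H\ot\mathcal H$:
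$$\Lambda=\frac16\sum_{I,c}\frac{\pi_{I,c}\ot\pi_{I,c}}{p_{I,c}},\qquad\Gamma=\frac16\sum_{I,c}\frac{\Sigma_{I,c}}{p_{I,c}}.$$
Here $\pi_{I,c}$ acts only on the factor $V$ of each copy of $\mathcal H$. A \emph{pattern} $P$ assigns to each block $i$ an operator $P_i\in\{1,\Lambda,\Gamma\}$. Put
$$\Phi(P)=\langle\psi\ot\psi,P_1\cdots P_m(\psi\ot\psi)\rangle.$$

\begin{Lem}\label{bounds}
We have $\Phi(\Lambda,\dots,\Lambda)\le K$, and $\Phi(P)\ge K^{-2}$ for every pattern $P$.
\end{Lem}
\begin{proof}
For a choice of an interval at each block with $P_i\ne1$, let $\mathbf c$ run through the choices of labels at these blocks. Write $\pi_{\mathbf c}$ and $p_{\mathbf c}$ for the products of the $\pi_{I,c}$ and of the $p_{I,c}$. Then $\Phi(\Lambda,\dots,\Lambda)$ is an average of sums $\sum_{\mathbf c}\langle\psi,\pi_{\mathbf c}\psi\rangle^2/p_{\mathbf c}$. Each sum is at most $K$, because $\langle\psi,\pi_{\mathbf c}\psi\rangle\le Kp_{\mathbf c}$.

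Next we show that $\Phi(P)$ does not change when $\C'$ is replaced by $\C$. Put $B=W\ot R^\vee$ and identify $V\ot V$ with $(\pi_\one\ot1)\Hom(\one,B\ot B)$. Consider the operator on $V\ot V$ which projects onto the label $c$ at $Z_I$ in both copies, and exchanges the two factors $H_{I,c}$. It has size $O(tn)$. To see this, apply the two projections, braid the two cables $Z_I$ to the middle of $B\ot B$, and cross them once. Then braid them back and apply $\pi_\one\ot1$. By naturality this exchanges the multiplicity spaces and leaves one crossing of two $c$-strands. In a matrix coefficient the crossing contributes the factor $\Tr(\sigma_{c,c})/d_c^2=\theta_c/d_c$. This factor is the same in $\C'$, and we divide by it.

The operator $\sigma^2$ acts on $\pi_c(\pi_a\ot\pi_b)$ by $\theta_c/(\theta_a\theta_b)$. So the spectral projection $e_z$ of $\sigma$ for an eigenvalue $z$ is $(1+\sigma/z)/2$ times a sum of these projections. It has size $O(t^2)$, with the same expression in $\C'$, and $\sum_ze_z\ot\ol{e'_z}$ projects onto the fixed space of $\sigma\ot\ol{\sigma'}$.

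It follows that $\Phi(P)$ is a linear combination, with coefficients determined by $\C$, of products
$$\langle u_\alpha\ot u_\beta,f(u_\gamma\ot u_\epsilon)\rangle\ \ol{\langle u'_\alpha\ot u'_\beta,h'(u'_\gamma\ot u'_\epsilon)\rangle},$$
where $f,h$ have size $O(mtn)=O(n^2)$. By \eqref{transfer} the primes can be dropped.

So let $\C'=\C$. Let $\Theta_{I,c}$ be the projection onto the vector of $H_{I,c}\ot\ol{H_{I,c}}$ that corresponds to the identity map. This vector lies in $G_{I,c}$, so both $\pi_{I,c}\ot\pi_{I,c}$ and $\Sigma_{I,c}$ dominate $\Theta_{I,c}\ot\Theta_{I,c}$. Hence $\Phi(P)$ is at least an average of sums
$$\sum_{\mathbf c}\frac{\langle\psi,\Theta_{\mathbf c}\psi\rangle^2}{p_{\mathbf c}}\ge\Bigl\langle\psi,\sum_{\mathbf c}\Theta_{\mathbf c}\psi\Bigr\rangle^2.$$
The projection $\sum_{\mathbf c}\Theta_{\mathbf c}$ fixes the unit vector $\Omega\in V\ot\ol V$ that corresponds to the identity of $V$. Since $|\langle\Omega,\psi\rangle|^2=d/\dim V\ge1/K$, the lemma follows.
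\end{proof}

A family of unitaries $U_{I,c}\colon H_{I,c}\to H'_{I,c}$ defines a trace-preserving $*$-isomorphism $\alpha_I\colon\End(Z_I)\to\End(Z'_I)$. Write $\|h\|_\tau^2=\tau(h^*h)$.

\begin{Prop}\label{approx}
There is a constant $C_\delta$ with the following property. If $\C,\C'$ agree up to $C_\delta L^{10}$ crossings, then there are unitaries $U_{I,c}$ such that
\begin{enumerate}
\item $\|\alpha_J(u)-\alpha_I(u)\|_\tau=o(1)$ for all $I\subset J$ and all unitaries $u\in\End(Z_I)$;
\item $\|\alpha_{23}(\sigma)-\sigma'\|_\tau=o(1)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Take $m=\lceil C_1L^4\rceil$, with $C_1$ large in terms of $\delta$. Then $C_0n^2=O_\delta(L^{10})$.

Start with $\Lambda$ at every block. As long as replacing some $\Lambda$ by $1$ or by $\Gamma$ multiplies $\Phi$ by less than $1-\delta$, make that replacement. By Lemma~\ref{bounds} this stops after $j\le3\delta^{-1}\ln K$ steps. Let $P$ be the final pattern and $\Phi=\Phi(P)$. Let $\mathcal S$ be the set of blocks still carrying $\Lambda$. By \eqref{K}, $|\mathcal S|\ge m/2$ for large $C_1$.

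\emph{Choice of a block.} For a Hilbert space $G$, the projection onto the symmetric square is $\binom{\dim G+1}2$ times the average of $vv^*\ot vv^*$ over unit vectors $v\in G$. Therefore
$$P_1\cdots P_m=\int\Pi_x\ot\Pi_x\,dx$$
for a positive product measure $dx$. Here $x$ consists of a pair $(I,c)$ at each $\Lambda$-block and a triple $(I,c,v)$ at each $\Gamma$-block, and $\Pi_x$ is the product of the corresponding projections $\pi_{I,c}$ and $vv^*$. The measure at a $\Gamma$-block has total mass $\exp(O_\delta(L^2))$.

Put $a(x)=\langle\psi,\Pi_x\psi\rangle$, and let $\mathbb E$ denote expectation for the probability measure $a(x)^2dx/\Phi$. Let $p(x)$ be the product of the $p_{I,c}$ over $\mathcal S$. The normalized vector $\Pi_x\psi$ defines a state on the matrix algebra $\bigotimes_{\mathcal S}\End(H_{I,c})$. By \eqref{dom} this state is at most $Kp(x)/a(x)$ times the normalized trace. Its relative entropy with respect to that trace is thus at most $\ln(Kp(x)/a(x))$. Moreover
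$$\mathbb E\,\frac{p(x)^2}{a(x)^2}\le\frac1\Phi\int p(x)^2dx\le K^2\exp(O_\delta(jL^2)).$$
By Jensen's inequality the expected relative entropy is $O_\delta(L^2\log K)$. For large $C_1$ this is at most $\delta^2m/4$, again by \eqref{K}. Relative entropy with respect to a product state is superadditive. So for some block $i\in\mathcal S$ the marginal density matrix $\kappa$ on its factor $H_{I,c}$ has expected relative entropy at most $\delta^2/2$. Pinsker's inequality gives
\begin{equation}\label{pinsker}
 \mathbb E\,\bigl\|\kappa-1/\dim H_{I,c}\bigr\|_1\le\delta.
\end{equation}

\emph{Choice of a state.} Let $\Phi_1$ and $\Phi_\Gamma$ be the values of $\Phi$ when $P_i$ is replaced by $1$ and by $\Gamma$. Both are at least $(1-\delta)\Phi$. Now let $x$ range over the data at the blocks other than $i$, with probability measure $a(x)^2dx/\Phi_1$. The normalized vector $\Pi_x\psi$ defines a state $\omega$ on the algebra of block $i$. For each pair $(I,c)$ we use the following notation, with $\tr$ the ordinary trace:
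\begin{itemize}
\item $p=p_{I,c}$ and $q=\omega(\pi_{I,c})$;
\item $\rho$ is the density of $\omega$ compressed to $G_{I,c}$, so that $\tr\rho\le q$;
\item $\kappa$ is the normalized marginal of $\omega$ on $H_{I,c}$.
\end{itemize}
The means of
$$\frac16\sum_{I,c}\frac{q^2}p\qquad\text{and}\qquad\frac16\sum_{I,c}\frac{(\tr\rho)^2+\tr\rho^2}{2p}$$
are $\Phi/\Phi_1$ and $\Phi_\Gamma/\Phi_1$. We have $\sum_cp=\sum_cq=1$ and $\tr\rho^2\le q\|\rho\|$. Together with \eqref{pinsker}, this shows that the three nonnegative quantities
$$\sum_{I,c}\frac{(q-p)^2}p,\qquad\sum_{I,c}\frac{q^2}p\Bigl(1-\frac{\|\rho\|}q\Bigr),\qquad\sum_{I,c}\frac{q^2}p\Bigl\|\kappa-\frac1{\dim H_{I,c}}\Bigr\|_1$$
have mean $O(\delta)$. Fix an $x$ for which all three are $O(\delta)$.

By the first bound, $\sum_c|q-p|$ and $\sum_c|q^2/p-p|$ are $o(1)$. By the other two, the following holds outside a set of labels $c$ of total weight $o(1)$: the state $\omega$ conditioned on $\pi_{I,c}$ is within $o(1)$ of the state of a unit vector of $G_{I,c}$, and the marginal of this vector is within $o(1)$ of the normalized trace. Since $\dim H_{I,c}=\dim H'_{I,c}$, the Schmidt decomposition shows that the vector is within $o(1)$ of
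\begin{equation}\label{xi}
 \xi_{I,c}=(\dim H_{I,c})^{-1/2}\sum_e e\ot\ol{U_{I,c}e}
\end{equation}
for a unitary $U_{I,c}$. Here $e$ runs through an orthonormal basis. For the exceptional labels choose $U_{I,c}$ arbitrarily. Then
$$\omega(h\ot\ol{h'})=\tau(\alpha_I(h)h'^*)+o(1)$$
for all contractions $h\in\End(Z_I)$ and $h'\in\End(Z'_I)$. Applying this for both $I$ and $J$ to $u\ot\ol{\alpha_I(u)}$ gives (1). The definition of $G_{23,c}$ gives $\omega(\sigma\ot\ol{\sigma'})=1-o(1)$, and hence (2).
\end{proof}

\section{The Lagrangian algebra of an approximate isomorphism}\label{sec:alg}

Throughout this section we assume the conclusion of Proposition~\ref{approx}, and take $\delta$ small. We work in $\D=\C\boxtimes\ol{\C'}$. The complex conjugate category $\ol{\C'}$ is equivalent to $\C'$ with the reverse braiding. For morphisms of $\D$ put $\|f\|_2^2=\Tr(f^*f)/N$, and write $f\approx g$ if $\|f-g\|_2=o(1)$. The operator norm is $\|f\|$.

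Let $Y=\bigoplus_aa\boxtimes\ol{a'}$, an object of dimension $N$. A family of unitaries $J\colon\Hom(c,a\ot b)\to\Hom(c',a'\ot b')$ defines a morphism $w_J\colon Y\to Y\ot Y$ with components
$$\sqrt{\frac{d_ad_b}{Nd_c}}\ \sum_ee\boxtimes\ol{Je}.$$
For $\C'=\C$ and $J=1$ this is the comultiplication of the Longo--Rehren Frobenius algebra \cite{LR}. Elements of $\End(Y)$ are functions on the labels, and for $w=w_J$ we have
$$\Tr\bigl(w^*(h_1\ot h_2)wh_3\bigr)=\frac1N\sum_{a,b,c}N_{ab}^cd_ad_bd_c\,h_1(a)h_2(b)h_3(c).$$
This equals $N\tau(h_1)\tau(h_2)\tau(h_3)$ as soon as one of the $h_i$ is the identity. Hence
\begin{equation}\label{flat}
 w^*(1\ot h)w=w^*(h\ot1)w=\tau(h)\cdot1,\qquad\Tr_Y(ww^*)=1.
\end{equation}
By symmetry, the same holds for all rotations of $w$ or $w^*$ with one input and two outputs. In particular these are all isometries.

\begin{Lem}\label{four}
There are morphisms $w_{01},w_{12},w_{02},u$ of the form $w_J$ with
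$$(1\ot w_{12})w_{01}\approx(u\ot1)w_{02},\qquad\sigma w_{12}\approx w_{12}.$$
\end{Lem}
\begin{proof}
Conjugation by $\sigma$ carries $\End(Z_2)$ to $\End(Z_3)$. So by Proposition~\ref{approx}, $\alpha_2$ and $\alpha_3$ agree up to $o(1)$ on the unitaries of $\End(Z)$, and we may assume $U_{3,c}=U_{2,c}$. The vectors \eqref{xi} define isometries $v_I\colon Y\to Z_I\boxtimes\ol{Z'_I}$ with $v_2=v_3$ and $\sigma v_{23}\approx v_{23}$.

Split an interval $I$ into two intervals $I_1,I_2$. Then
$$H_{I,c}=\bigoplus_{a,b}H_{I_1,a}\ot H_{I_2,b}\ot\Hom(c,a\ot b).$$
The family $U_I$ intertwines $h_1\ot h_2$ with $\alpha_{I_1}(h_1)\ot\alpha_{I_2}(h_2)$ up to $o(1)$ in $\|\cdot\|_\tau$, uniformly over unitaries $h_1,h_2$. Average over the two unitary groups, and take the unitary part of the polar decomposition. This shows that $U_I$ is within $o(1)$ of $\bigoplus U_{I_1,a}\ot U_{I_2,b}\ot J$ for some unitaries $J$. By \eqref{regular} we get $v_I\approx(v_{I_1}\ot v_{I_2})w_J$.

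Let $w_{01},w_{12},w_{02},u$ belong to the splittings $1|23$, $2|3$, $12|3$ and $1|2$. By \eqref{flat}, $\|(1\ot f)w_J\|_2=\|(f\ot1)w_J\|_2=\|f\|_2$ for every $f$ with source $Y$, so the approximations can be composed. The two resulting expressions for $v_{123}$ give the first relation. The second follows from $\sigma v_{23}\approx v_{23}$ and naturality.
\end{proof}

Let $w_{ji}\colon Y\to Y^\vee\ot Y$, for $i<j$, be obtained from $w_{ij}^*$ by bending its first input. For every ordering $(i,j,k)$ of $0,1,2$ we have
\begin{equation}\label{tet}
 (1\ot w_{jk})w_{ij}\approx(u_{ijk}\ot1)w_{ik},
\end{equation}
where $u_{ijk}$ is the appropriate rotation of $u$ or $u^*$. Indeed, both sides are isometries. Their inner product is the value of one and the same tetrahedral diagram on the sphere, or of its mirror image.

For $f\colon Y\ot x\to Y\ot y$ define
\begin{gather*}
 T_{ij}f=(w_{ij}^*\ot1_y)(1\ot f)(w_{ij}\ot1_x),\\
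 \|f\|_*^2=\max\bigl(\|\Tr_xf^*f\|,\ \|\Tr_yff^*\|\bigr).
\end{gather*}
Then $\|f\|_2\le\|f\|_*$, and $\|f\|\le\|f\|_*$ if $x$ or $y$ is $\one$. The operator $T_{ji}$ is the adjoint of $T_{ij}$. Both commute with taking adjoints, with bending $x$ or $y$, and with composing or tensoring on the legs $x,y$. By \eqref{flat},
\begin{equation}\label{smooth}
 \|(1\ot f)(w_{ij}\ot1)\|_2=\|f\|_2,\qquad\|T_{ij}f\|_*\le\|f\|_2.
\end{equation}
Substituting \eqref{tet} on both sides of $f$ gives
\begin{equation}\label{compose}
 \|T_{ij}T_{jk}f-T_{ik}f\|_2=o(1)\|f\|_*.
\end{equation}

Let $M=Y^\vee\ot Y$. Through $\Hom(Y\ot x,Y)=\Hom(x,M)$, each $T_{ij}$ becomes a contraction in $\End(M)$. Put $Q=T_{12}T_{21}$, so that $0\le Q\le1$. From now on $P$ is the spectral projection of $Q$ for $[1/2,1]$. Let $A\subset M$ be its image, and let $E(x,y)$ be its image in $\Hom(Y\ot x,Y\ot y)$.

\begin{Lem}\label{spectral}
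The following hold.
\begin{enumerate}
\item The eigenvalues of $Q$ on $E(x,y)$ are $1-o(1)$. For $g\in E(x,y)$ we have $\|g\|_*\le(1+o(1))\|g\|_2$.
\item $\dim A=(1+o(1))N$.
\item $A$ contains $\one$ once. It contains no $a\boxtimes\one$ or $\one\boxtimes\ol{a'}$ with $a\ne\one$.
\item If $g\in E(x,y)$, $h\in E(y,z)$ and one of $x,y,z$ is $\one$, then
$$\|(1-P)(hg)\|_2=o(1)\|h\|_2\|g\|_2.$$
\end{enumerate}
\end{Lem}
\begin{proof}
(1) By \eqref{smooth} and \eqref{compose}, interchanging $T_{ij}T_{jk}$ and $T_{ik}$ inside a product of $T$'s costs $o(1)$ in operator norm, provided another factor stands to the right. Four such moves take
$$Q^2\ \text{ to }\ T_{12}T_{20}T_{01}T_{12}T_{21},\quad T_{12}T_{20}T_{02}T_{21},\quad T_{10}T_{02}T_{21},\quad Q.$$
So $\|Q^3-Q^2\|=o(1)$, which gives the first claim. For the second, apply \eqref{smooth} to $g=Q(Q^{-1}g)$.

(2) For $v\colon Y\to B\ot Y$, the operation $f\mapsto v^*(1_B\ot f)(v\ot1)$ is an endomorphism of $M$. Closing its diagram shows that its categorical trace is the squared length of $\Tr_Yv\in\Hom(\one,B)$. For $T_{ij}T_{ji}$ this vector is a cup, by \eqref{flat}, so $\Tr(T_{ij}T_{ji})=N$. For $T_{10}T_{02}T_{21}$, pair the vector with the bent form of $u_{102}$, which has length $\sqrt N$. The result is the inner product of the two sides of \eqref{tet}, namely $(1-o(1))N$. Together with H\"older's inequality this gives
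$$(1-o(1))N\le\Tr(T_{10}T_{02}T_{21})\le N^{1/2}N^{1/4}(\Tr Q^2)^{1/4}.$$
Hence $\Tr((1-P)Q)\le2\Tr(Q-Q^2)=o(1)N$. Now use $\Tr Q=N$ and (1).

(3) On $\Hom(Y\ot(a\boxtimes\one),Y)=\bigoplus_b\Hom(b\ot a,b)$ the unitaries $J$ cancel in the formula for $T_{12}$. So $T_{12}$ is the same operator as for the Longo--Rehren algebra of $\C$. There it projects onto the left $Y$-module maps, a space isomorphic to $\Hom(a\boxtimes\one,Y)$. Thus $T_{12}=0$ for $a\ne\one$, while $T_{12}h=\tau(h)\cdot1$ for $a=\one$. The argument for the second factor is the same.

(4) Taking adjoints if necessary, we may assume that $y$ or $z$ is $\one$. By (1) and \eqref{smooth}, the operator norms of $h$ and $T_{21}h$ are then $O(\|h\|_2)$, and that of $Qh-h$ is $o(1)\|h\|_2$. Inserting $1-w_{ij}w_{ij}^*$ between the two factors gives, for any composable $h,g$,
$$\|T_{ij}(hg)-(T_{ij}h)(T_{ij}g)\|_2\le\|h\|\,\bigl(\|g\|_2^2-\|T_{ij}g\|_2^2\bigr)^{1/2}.$$
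Apply this to $T_{21}$ and the pair $h,g$, and then to $T_{12}$ and the pair $T_{21}h,T_{21}g$. It follows that $Q(hg)$, $(Qh)(Qg)$ and $hg$ differ by $o(1)\|h\|_2\|g\|_2$. Finally $\|(1-P)f\|_2\le2\|f-Qf\|_2$ for every $f$.
\end{proof}

To make $A$ an algebra we need a norm that is stable under bending. Regard a morphism as a planar diagram with a given cyclic sequence of legs. A \emph{flattening} is obtained by taking a nonempty proper cyclic interval of the legs as inputs and the others as outputs. Let $\pl f$ be the largest operator norm of a flattening of $f$.

If $f\bullet g$ is obtained by joining some consecutive legs of $f$ to consecutive legs of $g$, leaving at least one leg of each free, then
\begin{equation}\label{planar}
 \pl{f\bullet g}\le\pl f\,\pl g.
\end{equation}
Indeed, consider a flattening of $f\bullet g$. If the free legs of one factor are all inputs, direct the joined legs out of that factor. If they are all outputs, direct the joined legs into it. Otherwise take either direction. In each case the flattening is a composite of flattenings of $f$ and $g$, tensored with identities.

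The object $M$ has its usual associative multiplication $\mu$, and a unitary identification with its dual. Under this identification $\mu$ is invariant under rotation, and $\mu^*$ is obtained from $\mu$ by bending either input. Since $Q$ commutes with adjoints and with bending, $P$ is self-dual. So $\mu_0=P\mu|_{A\ot A}$ has the same two properties.

\begin{Lem}\label{almost}
We have $\pl{\mu_0}=O(1)$ and
$$\pl{\mu_0(\mu_0\ot1)-\mu_0(1\ot\mu_0)}=o(1),\qquad\|\mu_0\mu_0^*-1\|=o(1),\qquad\mu_0\sigma\approx\mu_0.$$
\end{Lem}
\begin{proof}
Let $f\in E(A,\one)$ correspond to the inclusion $A\subset M$. Then $\|f\|_2^2=\dim A/N$, so both $\|f\|_2$ and $\|f\|_*$ are $1+o(1)$. The restriction $\mu|_{A\ot A}$ corresponds to $f(f\ot1)$. Put $\nu=(1-P)\mu|_{A\ot A}$.

For $v\colon z\to A\ot A$, the morphism $\mu v$ corresponds to $fh$, where $h=(f\ot1)(1\ot v)$ lies in $E(z,A)$ and $\|h\|_2=\|v\|_2$. Thus $\|\mu_0\|=O(1)$, and Lemma~\ref{spectral}(4) gives $\|\nu\|=o(1)$. For $v\colon z\to A$ put $g=f(1\ot v)\in E(z,\one)$, so that $\|g\|_2=\|v\|_2$. Then $\mu(v\ot1_A)$ and $\mu(1_A\ot v)$ correspond to $f(g\ot1)$ and $g(f\ot1)$. After bending the last leg, these are composites through $Y$. So Lemma~\ref{spectral}(4) also bounds the other two flattenings of $\nu$, and $\pl\nu=o(1)$. As $\mu$ is associative, the associator of $\mu_0$ is a difference of two diagrams, each made of two rotated copies of $\nu$. Now apply \eqref{planar}.

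With $v$ and $g$ as above,
$$\|\mu_0^*v\|_2^2=\|\mu_0(1\ot v)\|_2^2=\tau(ff^*\cdot\Tr_zg^*g)+o(1)\|v\|_2^2.$$
We have $0\le ff^*\le1+o(1)$ and $\tau(ff^*)=1+o(1)$, so $\tau(|ff^*-1|)=o(1)$. Also $\|\Tr_zg^*g\|=O(\|v\|_2^2)$. Hence $\|\mu_0^*v\|_2^2=(1+o(1))\|v\|_2^2$ for all $v$, which gives the second estimate.

For the last one put $w=w_{12}$, $F=f^*$ and $G=T_{21}F$. Define two morphisms $Y\ot Y\to Y\ot Y\ot A$ by
$$G_1=(1\ot\sigma_{Y,A}^{-1})(G\ot1),\qquad G_2=1\ot G.$$
Since $(w^*\ot1)G_2w=QF\approx F$ and $\|G_2w\|_2\le\|F\|_2$, we have $G_2w\approx(w\ot1)F$. Compose with $\sigma_{Y,Y}\ot1$ and use $\sigma w\approx w$. This gives $G_1w\approx(w\ot1)F$. The errors stay $o(1)$, here and in the next step, because $\|F\|_*$ and $\|G\|_*$ are bounded. Applying the two relations in succession, in either order, we get
$$(G_2\ot1)G_1w\approx(w\ot1\ot1)(F\ot1)F\approx(G_1\ot1)G_2w.$$
By naturality, $(G_2\ot1)G_1=(1\ot1\ot\sigma_{A,A}^{-1})(G_1\ot1)G_2$. Taking adjoints gives $f(f\ot1)(1\ot\sigma_{A,A})\approx f(f\ot1)$, and so $\mu_0\sigma\approx\mu_0$.
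\end{proof}

\begin{Lem}\label{newton}
There is an associative multiplication $\mu_\infty$ on $A$ with $\pl{\mu_\infty-\mu_0}=o(1)$.
\end{Lem}
\begin{proof}
Let $\eta=o(1)$ bound the first two errors in Lemma~\ref{almost}. We write planar diagrams with elements, and denote the cup $\one\to A\ot A$ by $e'\ot e''$. Consider a multiplication at distance $\beta\le1$ from $\mu_0$ in the norm $\pl\cdot$. Let $\phi(x,y,z)=(xy)z-x(yz)$ be its associator, and $\gamma=\pl\phi$. Put
$$h(x,y)=e'\phi(e'',x,y),\qquad\text{so that}\quad\pl h=O(\gamma).$$
Every multiplication satisfies
$$\phi(sx,y,z)-\phi(s,xy,z)+\phi(s,x,yz)-\phi(s,x,y)z=s\,\phi(x,y,z).$$
Set $s=e''$ and multiply by $e'$ on the left. We make three kinds of replacements, and estimate the errors by \eqref{planar}.
\begin{itemize}
\item The identity $e'\ot e''x=xe'\ot e''$ holds for $\mu_0$. Using it in the first term costs $O(\beta\gamma)$.
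\item Moving one pair of brackets in the first and in the fourth term costs $O(\gamma^2)$.
\item The map $x\mapsto e'(e''x)$ is $\mu_0\mu_0^*$ for $\mu_0$. Replacing it by the identity on the right costs $O((\beta+\eta)\gamma)$.
\end{itemize}
The result is
$$xh(y,z)-h(xy,z)+h(x,yz)-h(x,y)z=\phi(x,y,z)+O((\beta+\gamma+\eta)\gamma).$$
So adding $h$ to the multiplication gives an associator of norm $O((\beta+\gamma+\eta)\gamma)$. Iterate, starting from $\mu_0$. For small $\eta$, induction shows that after $i$ steps $\gamma\le2^{-i}\eta$ and $\beta=O(\eta)$. The multiplications converge to the required $\mu_\infty$.
\end{proof}

We shall use two published results.
\begin{enumerate}
\item[(a)] Let $A$ be an algebra in a modular category with $\Hom(\one,A)=\mathbb C$, and suppose that its trace pairing is nondegenerate. This pairing makes $A$ a symmetric Frobenius algebra whose comultiplication is a section of its multiplication. Its left center is a commutative subalgebra, which is separable if its dimension is nonzero. See \cite[Lemmas~2.3 and~2.5]{KR} and \cite[Proposition~2.37]{FFRS}.
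\item[(b)] Let $A$ be a connected commutative separable algebra in a product $\mathcal A\boxtimes\mathcal B$ of braided fusion categories, meeting each factor only in $\one$. Then $\mathcal A$ has a fusion subcategory with the same Frobenius--Perron dimension as $A$, whose reverse is braided equivalent to a subcategory of $\mathcal B$. See \cite[Lemma~3.5 and Theorem~3.6]{DNO}.
\end{enumerate}

\begin{Prop}\label{exact}
If $\delta$ is smaller than a suitable absolute constant, then $\C$ and $\C'$ are braided equivalent.
\end{Prop}
\begin{proof}
Give $A$ the multiplication $\mu_\infty$. Left and right multiplication by $e'e''\in\Hom(\one,A)$ are within $o(1)$ of $\mu_0\mu_0^*$ in operator norm, so they are invertible. As $\Hom(\one,A)$ has dimension one, a multiple of $e'e''$ is an idempotent acting invertibly, and hence a unit.

By associativity, the trace pairing consists of two copies of $\mu_\infty$ joined along two legs. For $\mu_0$ this diagram is a bent form of $\mu_0\mu_0^*$. By \eqref{planar}, the trace pairing is therefore within $o(1)$ of the self-duality of $A$ in operator norm. So it is nondegenerate, and (a) applies. Let $\varepsilon\colon\one\to A\ot A$ be the dual copairing. Then $\mu_\infty(\mu_\infty\ot1)(1\ot\varepsilon)=1$, while
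$$p=\mu_\infty(\mu_\infty\sigma\ot1)(1\ot\varepsilon)$$
is the standard idempotent onto the left center $A_0$. Lemmas~\ref{almost} and~\ref{newton} give $\mu_\infty\sigma\approx\mu_\infty$, and thus $p\approx1$. By Lemma~\ref{spectral}(2),
$$\dim A_0=\Tr p=(1+o(1))N>N/2.$$

By (a), (b) and Lemma~\ref{spectral}(3), a fusion subcategory of $\C$ of dimension greater than $N/2$ is braided equivalent to a subcategory of $\C'$. In a modular category, the dimensions of a fusion subcategory and of its centralizer have product $N$ \cite{Mug}. So a proper fusion subcategory has dimension at most $N/2$, and the two subcategories are $\C$ and $\C'$.
\end{proof}

\section{A complete invariant}\label{sec:main}

We now collect all short links into one.

\begin{Def}
Draw an unknot without crossings, with $2b$ vertical strands. At the top they are joined in the pairs $(1,2),\dots,(2b-1,2b)$. At the bottom they are joined in the pairs $(2,3),\dots,(2b-2,2b-1)$ and $(1,2b)$. Place $b$ such unknots side by side. Add $q$ layers of horizontal circles, all at different heights, where each layer has one circle around every interval of the $2b^2$ vertical strands. Finally add a distant unknot with one kink, and fix orientations. The resulting framed link $\mathcal L_{b,q}$ has $O(b^6q)$ crossings. Its \emph{tensor} in $\C$ is the family of its invariants, indexed by all colorings with labels of $\C$.
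\end{Def}

\begin{Lem}\label{universal}
For every $\ell\ge2$ there are $b,q\le\ell^{O(1)}$ with the following property. If a bijection of labels preserves the unit and the tensor of $\mathcal L_{b,q}$, then the two categories agree up to $\ell$ crossings.
\end{Lem}
\begin{proof}
Coloring a component by $\one$ erases it, so the tensors of all sublinks agree. These include $S$ and $T$. We may therefore disregard framings, orientations and components without crossings.

Put a diagram with at most $\ell$ crossings in plat position, with polynomially many bridges and crossings. Add zigzags, and unknots colored by $\one$, until there are $b$ components with $b$ bridges each. Number the strands in the order in which they are met along the components. Move the caps and the cups so that the strands appear in this order at both ends. This adds polynomially many crossings. The link is now obtained from the $b$ unknots of $\mathcal L_{b,q}$ by inserting a pure braid of polynomial length.

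By Reidemeister--Schreier rewriting, this braid is a product of polynomially many standard generators of the pure braid group and their inverses. Each of these is a product of at most four full twists, positive or negative, on intervals of strands. Up to framing, such a twist is $\sum_c\theta_c^{\pm1}\pi_c$. By \eqref{pic} it is a linear combination of colorings of the circle around that interval, with coefficients given by $S$ and $T$. Use one layer for each twist, and erase the unused circles.
\end{proof}

\begin{Thm}\label{main}
There is an absolute constant $C$, and for every $N\ge2$ a link $\mathcal L_{b,q}$ with at most $C(\log_2N)^C$ crossings, such that the following conditions are equivalent for all unitary modular categories $\C,\C'$ of dimension at most $N$.
\begin{enumerate}
\item $\C$ and $\C'$ are equivalent as ribbon categories.
\item The tensors of $\mathcal L_{b,q}$ in $\C$ and $\C'$ agree under a bijection of labels preserving the unit.
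\item $\C$ and $\C'$ agree up to $C(\log_2N)^{10}$ crossings.
\end{enumerate}
\end{Thm}
\begin{proof}
Condition (1) implies the other two. Fix an absolute $\delta$ for which Proposition~\ref{exact} holds. By Propositions~\ref{approx} and~\ref{exact}, agreement up to $\ell=C_\delta(\log_2N)^{10}$ crossings implies (1). Choose $b,q$ for this $\ell$ by Lemma~\ref{universal}, and take $C\ge C_\delta$ large enough to bound the size of the link. Then each of (2) and (3) implies agreement up to $\ell$ crossings.
\end{proof}

The center of a unitary fusion category of dimension $D$ is a unitary modular category of dimension $D^2$ \cite{Gal}. Two fusion categories are Morita equivalent exactly when their centers are braided equivalent \cite[Theorem~3.1]{ENO}. Since every pointed fusion category is unitary, the theorem covers the whole class of categories from which the examples of \cite{MS,KMS,LT} are drawn.

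\begin{Cor}
The Morita class of a unitary fusion category of dimension $D\geq2$ is determined by the invariants, in its center, of links with $O((\log D)^{10})$ crossings. In particular, links with $O((\log|G|)^{10})$ crossings determine $\mathcal Z(\Vect_G^\omega)$ among all unitary modular categories, for every nontrivial finite group $G$ and every three-cocycle $\omega$.\qed
\end{Cor}

\begin{Rem}
Positivity is used throughout Sections~\ref{sec:span}--\ref{sec:alg}, and we prove nothing about nonunitary categories. We do not claim that the equivalence induces the given bijection of labels. The exponent $10$ has not been optimized, and no lower bound on the number of crossings is proved here.
\end{Rem}

\begin{thebibliography}{BDGRTW19}

\bibitem[AR94]{AR}
N.~Alon and Y.~Roichman.
Random Cayley graphs and expanders.
{\em Random Structures Algorithms} 5 (1994).

\bibitem[BDGRTW19]{BDG}
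P.~Bonderson, C.~Delaney, C.~Galindo, E.~C. Rowell, A.~Tran, and Z.~Wang.
On invariants of modular categories beyond modular data.
{\em J. Pure Appl. Algebra} 223 (2019). arXiv:1805.05736.

\bibitem[BDSV15]{BDSV}
B.~Bartlett, C.~L. Douglas, C.~J. Schommer-Pries, and J.~Vicary.
Modular categories as representations of the 3-dimensional bordism 2-category.
arXiv:1509.06811.

\bibitem[BH12]{BH}
F.~G. S.~L. Brand\~ao and A.~W. Harrow.
Quantum de Finetti theorems under local measurements with applications.
arXiv:1210.6367.

\bibitem[BK01]{BK}
B.~Bakalov and A.~Kirillov, Jr.
{\em Lectures on tensor categories and modular functors}.
American Mathematical Society, 2001.

\bibitem[BKS17]{BKS}
B.~Barak, P.~K. Kothari, and D.~Steurer.
Quantum entanglement, sum of squares, and the log rank conjecture.
In {\em Proceedings of STOC}, 2017.

\bibitem[BSS07]{BSS}
P.~Bonderson, K.~Shtengel, and J.~K. Slingerland.
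Decoherence of anyonic charge in interferometry measurements.
{\em Phys. Rev. Lett.} 98 (2007).

\bibitem[DKP21]{DKP}
C.~Delaney, S.~Kim, and J.~Plavnik.
Zesting produces modular isotopes and explains their topological invariants.
arXiv:2107.11374.

\bibitem[DNO13]{DNO}
A.~Davydov, D.~Nikshych, and V.~Ostrik.
On the structure of the Witt group of braided fusion categories.
{\em Selecta Math.} 19 (2013). arXiv:1109.5558.

\bibitem[DT18]{DT}
C.~Delaney and A.~Tran.
A systematic search of knot and link invariants beyond modular data.
arXiv:1806.02843.

\bibitem[ENO11]{ENO}
P.~Etingof, D.~Nikshych, and V.~Ostrik.
Weakly group-theoretical and solvable fusion categories.
{\em Adv. Math.} 226 (2011).

\bibitem[FFRS06]{FFRS}
J.~Fr\"ohlich, J.~Fuchs, I.~Runkel, and C.~Schweigert.
Correspondences of ribbon categories.
{\em Adv. Math.} 199 (2006).

\bibitem[Gal14]{Gal}
C.~Galindo.
On braided and ribbon unitary fusion categories.
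{\em Canad. Math. Bull.} 57 (2014).

\bibitem[HM13]{HM}
A.~W. Harrow and A.~Montanaro.
Testing product states, quantum Merlin--Arthur games and tensor optimization.
{\em J. ACM} 60 (2013).

\bibitem[HT15]{HT}
T.~Hagge and M.~Titsworth.
Geometric invariants for fusion categories.
arXiv:1509.03275.

\bibitem[Joh88]{Joh}
B.~E. Johnson.
Approximately multiplicative maps between Banach algebras.
{\em J. London Math. Soc.} 37 (1988).

\bibitem[Kaz82]{Kaz}
D.~Kazhdan.
On $\varepsilon$-representations.
{\em Israel J. Math.} 43 (1982).

\bibitem[Kit06]{Kit06}
A.~Kitaev.
Anyons in an exactly solved model and beyond.
{\em Ann. Physics} 321 (2006).

\bibitem[Kit24]{Kit24}
A.~Kitaev.
Almost-idempotent quantum channels and approximate $C^*$-algebras.
arXiv:2405.02434.

\bibitem[KMS18]{KMS}
A.~Kulkarni, M.~Mignard, and P.~Schauenburg.
A topological invariant for modular fusion categories.
arXiv:1806.03158.

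\bibitem[KR08]{KR}
L.~Kong and I.~Runkel.
Morita classes of algebras in modular tensor categories.
{\em Adv. Math.} 219 (2008). arXiv:0708.1897.

\bibitem[LR95]{LR}
R.~Longo and K.-H. Rehren.
Nets of subfactors.
{\em Rev. Math. Phys.} 7 (1995).

\bibitem[LT26]{LT}
R.~Luo and J.~Tian.
Inequivalent modular tensor categories with identical $S$, $T$ and $W$.
arXiv:2609.33231.

\bibitem[MS17]{MS}
M.~Mignard and P.~Schauenburg.
Modular categories are not determined by their modular data.
arXiv:1708.02796.

\bibitem[M\"ug03]{Mug}
M.~M\"uger.
On the structure of modular categories.
{\em Proc. London Math. Soc.} 87 (2003).

\bibitem[MW26]{MW}
J.~McNamara and Z.~Wang.
Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories.
arXiv:2607.01322.

\end{thebibliography}
\end{document}
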